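\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}

\title{Quasi-isometries of non-uniform lattices\\ in connected Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove quasi-isometric rigidity for lattices in connected Lie groups with arbitrary radical, when the semisimple part of the lattice is non-uniform, irreducible and not virtually free. A finitely generated group quasi-isometric to such a lattice has a virtually polycyclic normal subgroup whose quotient is commensurable with that semisimple part. If the radical is nilpotent and has no nontrivial element fixed by a Levi subgroup, and all simple factors have higher rank, then every quasi-isometry comes from an automorphism of the Lie group. In particular $\Z^n\rtimes SL_n(\Z)$ is quasi-isometrically rigid for $n\geq 3$. The main tool is a fiber preservation theorem, known before for fibrations over trees, in which the fibers are recovered from the action of a group $\Gamma$ on $H^*(\Gamma;\F\Gamma)$.
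\end{abstract}

\section{Introduction}

The large scale geometry of lattices is best understood at the two ends of the Levi decomposition. Irreducible lattices in semisimple groups are quasi-isometrically rigid (see the survey \cite{Farb}). So are the classes of virtually nilpotent groups \cite{Gromov} and, by a recent preprint \cite{OAI} following \cite{EFW}, of virtually polycyclic groups. Much less is known when a radical and a noncompact Levi factor are both present. We begin with the most familiar example.

\begin{thm}\label{simple}
Let $n\geq 3$. Modulo a finite normal subgroup, every finitely generated group quasi-isometric to $\Z^n\rtimes SL_n(\Z)$ is commensurable with $\Z^n\rtimes SL_n(\Z)$.
\end{thm}

The first difficulty is to show that quasi-isometries respect the cosets of $\Z^n$. For fibrations with manifold fibers over a bushy tree, Farb and Mosher proved such a statement by coarse separation \cite[Theorem 7.7]{FM}. Dymarz \cite{Dym} applied it to the millefeuille spaces of amenable hyperbolic groups, showed that their quasi-isometries respect height, and asked how far this method extends. Separation is unavailable over a one-ended base such as $SL_n(\Z)$. We replace it with a condition on the module
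$$D(\Gamma)=\bigoplus_{j\geq 0}H^j(\Gamma;\F\Gamma).$$

\begin{defn}
A group $Q$ of type $F_\infty$ is \emph{anchored} if some finite subset of $D(Q)$ has finite pointwise stabilizer in $Q$.
\end{defn}

\begin{thm}\label{fiber}
Let $1\to N\to\Gamma\to Q\to 1$ be an extension of groups of type $F_\infty$, where $Q$ is anchored and $\dim D(N)=1$ (for instance, $N$ is virtually a Poincar\'e duality group). Let $f:\Gamma\to\Lambda$ be a quasi-isometry to a finitely generated group. Then $\Lambda$ has a finitely generated commensurated subgroup $P$ such that the Hausdorff distance between $f(xN)$ and $f(x)P$ is bounded independently of $x$. The group $P$ is quasi-isometric to $N$, and $f$ induces a quasi-isometry $Q\to\Lambda/P$. If $QI(Q)$ is countable, then $P$ can be chosen normal.
\end{thm}

Now let $\Gamma$ be a lattice in a connected Lie group $G$, and let $S$ be the quotient of $G$ by its largest amenable normal subgroup. The image $Q$ of $\Gamma$ in $S$ is a lattice, and the kernel $N$ of $\Gamma\to Q$ is virtually polycyclic. After passing to finite index, $Q=Q_c\times Q_n$, where $Q_c$ and $Q_n$ are the products of the uniform and of the non-uniform irreducible factors. We will see that $Q_n$ is always anchored. This leads to our main result, in which the radical is arbitrary.

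\begin{thm}\label{main}
Let $\Lambda$ be a finitely generated group quasi-isometric to $\Gamma$.
\begin{enumerate}
\item Suppose that $Q$ is irreducible and non-uniform, and that $S\not\cong PSL_2(\R)$. Then there is an exact sequence
$$1\to N'\to\Lambda\to Q'\to 1$$
in which $N'$ is virtually polycyclic and quasi-isometric to $N$, and $Q'$ is a lattice in $\Aut(S)$ commensurable with $Q$.
\item In general, $\Lambda$ has a commensurated subgroup $P$, quasi-isometric to the preimage of $Q_c$ in $\Gamma$, such that $\Lambda/P$ is quasi-isometric to $Q_n$. If $Q_c$ is trivial, then $P$ is virtually polycyclic.
\end{enumerate}
\end{thm}

Part (1) applies, for example, to the Jacobi groups of genus at least two, and to $\mathcal O^n\rtimes GL_n(\mathcal O)$ for $n\geq3$ and $\mathcal O$ the ring of integers of any number field.

In higher rank we can also describe what a quasi-isometry does along the fibers. Call a lattice $\Gamma<G$ \emph{admissible} if the following hold.
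\begin{itemize}
\item $G=U\rtimes S$, where $S$ is the group of real points of a simply connected semisimple algebraic group, and every simple factor of $S$ has real rank at least two.
\item $U$ is a simply connected nilpotent Lie group in which $S$ fixes no nontrivial element.
\item The image $Q$ of $\Gamma$ in $S$ is irreducible and non-uniform.
\end{itemize}
Then $\Gamma$ is cocompact in $\hat\Gamma=U\Gamma=U\rtimes Q$. An isomorphism $\Phi:G\to G'$ for which $\Phi(\hat\Gamma)$ is commensurable with $\hat\Gamma'$ therefore induces a quasi-isometry $\Gamma\to\Gamma'$.

\begin{thm}\label{strong}
Let $\Gamma<G$ and $\Gamma'<G'$ be admissible lattices.
\begin{enumerate}
\item Every quasi-isometry $\Gamma\to\Gamma'$ is at bounded distance from the one induced by a unique isomorphism $\Phi:G\to G'$ as above.
\item Modulo a finite normal subgroup, every finitely generated group quasi-isometric to $\Gamma$ is commensurable with a lattice in $G$. If $U$ is abelian, it is commensurable with $\Gamma$.
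\end{enumerate}
\end{thm}

Theorem \ref{simple} is the case $G=\R^n\rtimes SL_n(\R)$. Part (1) classifies admissible lattices up to quasi-isometry and computes their quasi-isometry groups. The condition on $U$ cannot simply be dropped, since a central one-parameter subgroup allows shearing by any Lipschitz function on $Q$.

For $U=1$, Theorem \ref{strong} is due to Eskin \cite{Esk}, and we use his theorem. In the presence of a radical, the closest results that we know are of two kinds. Products are treated by Kleiner and Leeb \cite{KL} (a nilpotent group times a symmetric space) and by Frigerio, Lafont and Sisto \cite{FLS} ($\Z^d$ times a non-uniform real hyperbolic lattice). Fibrations over trees are treated in \cite{FM,MSW,Why}, and Margolis \cite{Mar} proved the invariance of commensurated coarse Poincar\'e duality subgroups whose coset space has infinitely many ends. Theorem \ref{fiber} needs no hypothesis on ends. The quasi-isometry invariance of $H^*(\Gamma;\F\Gamma)$ is due to Gersten and Roe \cite{Ger,Roe}, and the study of its finite-dimensional invariant subspaces goes back to Farrell \cite{Far}. Our observation is that its stabilizers locate the fibers.\\

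\noindent{\bf Remark.} We do not prove rigidity for all lattices. An infinite Poincar\'e duality group is never anchored, so the method gives no information when $Q$ is uniform. When $Q$ is reducible we obtain only Theorem \ref{main}(2). The preprint \cite{OAI} is used only to obtain the words ``virtually polycyclic'' in Theorem \ref{main} when $N$ is not virtually nilpotent. Nothing else depends on it.

\subsection{Outline}
Section \ref{prelim} fixes terminology and states the results that we quote. Section \ref{cohom} studies $D(\Gamma)$. Theorems \ref{fiber} and \ref{main} are proved in Section \ref{proofmain}, and Theorem \ref{strong} in Section \ref{proofstrong}. The appendix proves a rigidity statement for Lipschitz sections that is used in Section \ref{proofstrong}.

\section{Preliminaries}\label{prelim}

Compactly generated groups carry left-invariant word metrics. A map $f$ is an \emph{$L$-quasi-isometry} if its image is $L$-dense and
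$$L^{-1}d(x,x')-L\leq d(f(x),f(x'))\leq L\,d(x,x')+L .$$
The self quasi-isometries of $Q$, up to bounded distance, form the group $QI(Q)$. Being of type $F_\infty$ is a quasi-isometry invariant \cite{Alo}.

Two subgroups of a group are \emph{commensurable} if their intersection has finite index in both. Two abstract groups are commensurable if they have isomorphic subgroups of finite index. A subgroup $P<\Lambda$ is \emph{commensurated} if it is commensurable with all its conjugates. Equivalently, any two left cosets of $P$ are at finite Hausdorff distance. We use this distance as the metric on $\Lambda/P$. When $P$ is normal it is the word metric of the quotient.

\begin{thm}[Auslander, Wang; see \cite{Rag,Geng}]\label{structure}
Let $\Gamma$ be a lattice in a connected Lie group $G$, and let $S$ be the quotient of $G$ by its largest amenable normal subgroup. Then $S$ is semisimple, with trivial center and no compact factors. The image of $\Gamma$ in $S$ is a lattice, and the kernel of $\Gamma\to S$ is virtually polycyclic.
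\end{thm}

\begin{thm}[\cite{Sch1,FS,Sch2,Esk}; see \cite{Farb}]\label{semisimple}
Let $Q<S$ and $Q'<S'$ be irreducible non-uniform lattices in connected semisimple groups with trivial center and no compact factors, other than $PSL_2(\R)$.
\begin{enumerate}
\item Every quasi-isometry $Q\to Q'$ is at bounded distance from the one induced by a unique isomorphism $\theta:S\to S'$ with $\theta(Q)$ commensurable with $Q'$. In particular $QI(Q)$ is the commensurator of $Q$ in $\Aut(S)$, and is countable.
\item If $\Delta$ is a finitely generated group quasi-isometric to $Q$, the resulting homomorphism $\Delta\to QI(Q)$ has finite kernel, and its image is commensurable with $Q$.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{Gromov,OAI}]\label{poly}
A finitely generated group quasi-isometric to a virtually nilpotent group is virtually nilpotent. A finitely generated group quasi-isometric to a virtually polycyclic group is virtually polycyclic.
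\end{thm}

We will repeatedly use the following triviality. Suppose that a group acts on a set, and that $V,V'$ are finite subsets. Then
\begin{equation}\label{cosets}
\begin{gathered}
\{g: gV\subseteq V'\}\text{ is a finite union of left cosets}\\
\text{of the pointwise stabilizer of }V.
\end{gathered}
\end{equation}

\section{Cohomology with compact supports}\label{cohom}

\subsection{Coarse cochains}
Let $\Gamma$ be finitely generated. A \emph{coarse $j$-cochain} is a function $\varphi:\Gamma^{j+1}\to\F$ whose support contains, for each $R$, only finitely many tuples of diameter at most $R$. The formula
$$c(\mathbf x)=\sum_{g\in\Gamma}\varphi(g^{-1}\mathbf x)\,g$$
identifies coarse cochains with equivariant maps $c:\Gamma^{j+1}\to\F\Gamma$. So the cohomology of coarse cochains is $D(\Gamma)$. The action of $\Gamma$ on $D(\Gamma)$ that comes from the right module structure of $\F\Gamma$ is given by $(g\varphi)(\mathbf x)=\varphi(g^{-1}\mathbf x)$.

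A quasi-isometry $f:\Gamma\to\Lambda$ pulls back coarse cochains. Maps at bounded distance are chain homotopic by the usual prism operator. Hence $f^*:D(\Lambda)\to D(\Gamma)$ is an isomorphism that depends only on the class of $f$.

\begin{lemma}\label{local}
Let $\Gamma$ be of type $F_\infty$, let $W\subseteq D(\Lambda)$ be finite, and let $L\geq1$.
\begin{enumerate}
\item There is a finite set $V\subseteq D(\Gamma)$ such that $f^*(f(x)W)\subseteq xV$ for all $x\in\Gamma$ and all $L$-quasi-isometries $f:\Gamma\to\Lambda$.
\item If $L$-quasi-isometries $f_i$ converge pointwise to $f$, then $f_i^*=f^*$ on $W$ for large $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a resolution $F_*$ of $\F$ by finitely generated free $\F\Gamma$-modules, and a chain map from $F_*$ to the standard resolution. The image of $F_j$ is spanned by tuples of diameter at most some $R_j$. The chain map is a homotopy equivalence. So the class of a coarse $j$-cocycle is determined by its values on tuples of diameter at most $R_j$.

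Let $\varphi$ represent a homogeneous component of an element of $W$, of degree $j$. Put $f_x(z)=f(x)^{-1}f(xz)$, so that
$$x^{-1}f^*(f(x)\varphi)=f_x^*\varphi .$$
The map $f_x$ is an $L$-quasi-isometry with $f_x(1)=1$. Therefore the tuples of diameter at most $R_j$ in the support of $f_x^*\varphi$ lie in a finite set that depends only on $\varphi$ and $L$. Since $\F$ is finite, there are finitely many possibilities for the class of $f_x^*\varphi$. This proves (1). In (2), the corresponding tuples for all the $f_i^*\varphi$ again lie in one finite set, on which $f_i=f$ for large $i$.
\end{proof}

\begin{lemma}\label{tame}
Let $Q$ be anchored. An $L$-quasi-isometry $\phi:Q\to Q$ acts trivially on $D(Q)$ if and only if it is at bounded distance from the identity. In that case the distance is bounded in terms of $L$.
\end{lemma}
\begin{proof}
One implication was noted above. Suppose $\phi^*$ is the identity, and let $W$ be a finite set with finite stabilizer. Lemma \ref{local} gives $x^{-1}\phi(x)W\subseteq V$ for all $x$, with $V$ finite and depending only on $L$. Apply \eqref{cosets}.
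\end{proof}

\subsection{Extensions}
\begin{lemma}\label{extension}
Let $1\to N\to\Gamma\to Q\to1$ be an extension of groups of type $F_\infty$ with $\dim D(N)=1$. Then $D(\Gamma)\cong D(Q)$ as $\Gamma$-modules. In particular $N$ acts trivially on $D(\Gamma)$.
\end{lemma}
\begin{proof}
Let $D(N)$ be concentrated in degree $d$. The cohomology of $N$ commutes with direct sums, so
$$H^i(N;\F\Gamma)=\bigoplus_{c\in Q}H^i(N;\F[c]),$$
where $c$ runs over the cosets of $N$. This vanishes for $i\neq d$. For $i=d$ each summand has exactly one nonzero element. The left action of $Q$ and the right action of $\Gamma$ permute the summands as they permute the cosets. Thus $H^d(N;\F\Gamma)\cong\F Q$ as a bimodule. The Lyndon--Hochschild--Serre spectral sequence has a single row and is natural in the coefficients. It gives equivariant isomorphisms $H^{d+j}(\Gamma;\F\Gamma)\cong H^j(Q;\F Q)$.
\end{proof}

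\subsection{Non-uniform lattices}
Being anchored is unaffected by passing to or from a subgroup of finite index, because the inclusion is an equivariant quasi-isometry.

\begin{prop}\label{anchored}
A finite product of irreducible non-uniform lattices in connected semisimple groups with trivial center and no compact factors is anchored.
\end{prop}
\begin{proof}
First let $Q<S$ be one such lattice. We may assume it is torsion-free. Then $Q$ acts freely and cocompactly on a contractible manifold $M$ with boundary. The boundary has, equivariantly, the homology of a spherical building $\Delta$ whose simplices are proper parabolic subgroups of $S$. In real rank one, $M$ is the symmetric space with disjoint open horoballs removed, and $\Delta$ is the discrete set of cusp points \cite{GR}. In higher rank, $Q$ is arithmetic \cite{Margulis}, $M$ is the Borel--Serre bordification, and $\Delta$ is the rational Tits building \cite{BS}.

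In particular $Q$ is of type $F_\infty$. By Poincar\'e--Lefschetz duality,
$$D(Q)\cong H_c^*(M;\F)\cong H_*(M,\partial M;\F)\cong\tilde H_*(\Delta;\F).$$
The last group is the space of top-dimensional reduced cycles of $\Delta$. Over $\F$ such a cycle is a finite set of chambers. Every chamber belongs to a cycle, namely an apartment.

The intersection of the stabilizers in $S$ of all chambers is a proper algebraic subgroup normalized by $Q$. By the Borel density theorem it is normal in $S$, so it meets the irreducible lattice $Q$ trivially. By the descending chain condition for algebraic subgroups, finitely many chambers $c_1,\dots,c_m$ give the same intersection. Choose cycles $z_i$ containing $c_i$. The stabilizer of $z_1,\dots,z_m$ in $Q$ acts faithfully on the finite set $\bigcup z_i$, so it is finite.

For a product, the K\"unneth formula gives $D(Q_1\times Q_2)=D(Q_1)\otimes D(Q_2)$. Over $\F$, an element $(q_1,q_2)$ that fixes a nonzero tensor $z\otimes z'$ fixes both $z$ and $z'$. So a product of anchored lattices is anchored.
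\end{proof}

\section{Proof of Theorems \ref{fiber} and \ref{main}}\label{proofmain}

\begin{proof}[Proof of Theorem \ref{fiber}]
Let $f$ be an $L$-quasi-isometry. Both $\Gamma$ and $\Lambda$ are of type $F_\infty$. Use $f^*$ to identify $D(\Lambda)$ with $D=D(\Gamma)$, so that both groups act on $D$. For $x\in\Gamma$ and $y\in\Lambda$ write $x\sim y$ if $d(f(x),y)\leq L$. Apply Lemma \ref{local} to $f$ and to a coarse inverse, after enlarging the given finite set by its translates under a ball. We obtain:
\begin{itemize}
\item[(a)] for every finite $W\subseteq D$ there is a finite $V$ with $yW\subseteq xV$ whenever $x\sim y$;
\item[(b)] for every finite $V\subseteq D$ there is a finite $W$ with $xV\subseteq yW$ whenever $x\sim y$.
\end{itemize}

By Lemma \ref{extension}, $N$ acts trivially on $D$, and there is a finite set $V_0\subseteq D$ whose pointwise stabilizer $N_0$ contains $N$ with finite index. Let $W$ be any finite set satisfying (b) for $V_0$, and let $P$ be its pointwise stabilizer in $\Lambda$. Choose $V_1$ satisfying (a) for $W$, and $W_1$ satisfying (b) for $V_1$. Fix $x\sim y$.

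If $n\in N$, then
$$yW\subseteq xV_1=xnV_1\subseteq f(xn)W_1 .$$
By \eqref{cosets}, $f(xn)^{-1}y$ lies in one of finitely many cosets $h_iP$, which do not depend on $x,y,n$. So $f(xn)\in yPh_i^{-1}$ is uniformly close to $yP$.

If $p\in P$, choose $x'\sim yp$. Then
$$xV_0\subseteq yW=ypW\subseteq x'V_1 .$$
By \eqref{cosets}, $x'^{-1}x$ lies in one of finitely many fixed cosets $g_iN_0$. So $x'$ is uniformly close to $xN$, and $yp$ is uniformly close to $f(xN)$.

Thus $f(xN)$ and $yP$ are at uniformly bounded Hausdorff distance whenever $x\sim y$. The Hausdorff distance between two cosets of $N$ is their distance in $Q$. Hence $P$ is commensurated, and $f$ induces a quasi-isometry $Q\to\Lambda/P$. Also $P$ is coarsely equivalent to $N$. So $P$ is coarsely connected, hence finitely generated, and it is quasi-isometric to $N$ for the word metrics.

Now suppose that $QI(Q)$ is countable. Transporting the action of $\Lambda$ on $\Lambda/P$ to $Q$ gives quasi-isometries $\phi_\lambda$ with uniform constants, and a homomorphism $\Lambda\to QI(Q)$. Let $P_0$ be its kernel. By Lemma \ref{tame}, $P_0$ is also the kernel of the resulting action on $D(Q)$, and its elements move $1\in Q$ by a uniformly bounded amount. So $P_0$ lies in a bounded neighborhood of $P$.

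The points $\phi_p(1)$, $p\in P$, also form a bounded set. Hence every sequence in $P$ has a subsequence along which $\phi_p$ and $\phi_{p^{-1}}$ converge pointwise to mutually inverse quasi-isometries. Give the group of automorphisms of the countable space $D(Q)$ the topology of pointwise convergence. By Lemma \ref{local}(2), the closure of the image of $P$ is a compact group whose elements are all induced by elements of $QI(Q)$. A countable compact group is finite, so $P\cap P_0$ has finite index in $P$. Therefore $P_0$ is commensurable with $P$, and we may replace $P$ by $P_0$.
\end{proof}

\noindent{\bf Remark.} Suppose that $\Lambda$ is itself an extension as in Theorem \ref{fiber}, with kernel $N'$. We are free to enlarge $W$ in the proof, so we can arrange that $P$ contains $N'$ with finite index. Then $f$ sends cosets of $N$ uniformly close to cosets of $N'$.

\begin{proof}[Proof of Theorem \ref{main}]
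Virtually polycyclic groups and uniform lattices are virtually fundamental groups of closed aspherical manifolds. So they are of type $F_\infty$, and $\dim D=1$ for each of them. By Theorem \ref{structure} and Lemma \ref{extension}, the same holds for the preimage of $Q_c$ in $\Gamma$. The quotient $Q_n$ is anchored by Proposition \ref{anchored}. Part (2) now follows from Theorems \ref{fiber} and \ref{poly}.

In part (1), $QI(Q)$ is countable by Theorem \ref{semisimple}(1), so we can take $P$ to be normal. The group $\Lambda/P$ is quasi-isometric to $Q$. By Theorem \ref{semisimple}(2) it maps, with finite kernel, onto a lattice $Q'<\Aut(S)$ commensurable with $Q$. The kernel $N'$ of $\Lambda\to Q'$ contains $P$ with finite index. So it is quasi-isometric to $N$, and it is virtually polycyclic by Theorem \ref{poly}.
\end{proof}

\section{Proof of Theorem \ref{strong}}\label{proofstrong}

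In this section and in the appendix, $S$ and $Q$ are as in the definition of an admissible lattice. The letters $U,U'$ denote simply connected nilpotent Lie groups on which $S$ acts without nontrivial fixed elements. By complete reducibility this property passes to invariant connected subgroups and to the corresponding quotients. We write $s\cdot u=sus^{-1}$.

Fix a maximal split abelian subalgebra $\fa$ of the Lie algebra $\fs$ of $S$, and a system of positive restricted roots. Let $\fs^+$ be the sum of the positive root spaces. A nonzero dominant weight is a nonnegative combination of simple roots, and it involves all the simple roots of some simple factor. By the assumption on ranks,
\begin{equation}\label{rank}
\text{every nonzero dominant weight involves at least two simple roots.}
\end{equation}

\subsection{Good flats}
Give $S$ a left-invariant Riemannian metric $d$, and put $\delta(g)=d(g,Q)$. Choose a nearest point $[g]\in Q$ to $g$, measurably and with $[qg]=q[g]$ for $q\in Q$. The subset $\{\delta>t\}$ of $Q\backslash S$ has measure $O(e^{-ct})$ for some $c>0$ (see \cite{KM}). Applying the Borel--Cantelli lemma to a lattice in $\fa$, we see that almost every $g\in S$ satisfies
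$$\delta(g\exp a)=o(|a|)\qquad\text{as }a\to\infty\text{ in }\fa .$$
We call such $g$ \emph{good}. As in \cite{Esk}, good flats are our substitute for the flats that one would use if $Q$ were uniform.

\subsection{Sections}
Fix a finite symmetric generating set of $Q$, and let $B\subseteq U$ be compact. A map $\sigma:Q\to U$ is a \emph{$B$-Lipschitz section} if $\sigma(q)^{-1}\sigma(qs)\in q\cdot B$ for all $q\in Q$ and all generators $s$. This is a quantitative way of saying that $q\mapsto\sigma(q)q$ is a Lipschitz map into $U\rtimes Q$. The next proposition is proved in the appendix.

\begin{prop}\label{sections}
\begin{enumerate}
\item If $u\in U$ and $\{q^{-1}\cdot u:q\in Q\}$ is bounded, then $u=1$.
\item For every compact $B\subseteq U$ there is a compact $B'\subseteq U$ with the following property. For each $B$-Lipschitz section $\sigma$ there is $v\in U$ such that $v^{-1}\sigma(q)\in q\cdot B'$ for all $q\in Q$.
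\end{enumerate}
\end{prop}

By (1), the element $v$ in (2) is unique, even if $B'$ is enlarged.

\subsection{Maps between fibers}
For a representation $V$ of $S$ and $a\in\fa$, let $V_a^{>}$ and $V_a^{\geq}$ be the sums of the weight spaces $V_\chi$ with $\chi(a)>0$ and $\chi(a)\geq0$ respectively.

\begin{lemma}\label{linear}
Let $V,V'$ be representations of $S$ without nonzero fixed vectors. Suppose that $T\in\Hom(V,V')$ satisfies $T(gV_a^{>})\subseteq g(V')_a^{\geq}$ for all $g\in S$ and $a\in\fa$. Then $T$ is $S$-equivariant.
\end{lemma}
\begin{proof}
The maps with this property form a subrepresentation of $\Hom(V,V')$. If $S$ acts nontrivially on it, then it contains some $T\neq0$ that commutes with $\fs^+$ and has a nonzero dominant weight $\mu$.

Suppose that $TV_\chi\neq0$ and $\chi\neq0$. Then $\chi(a)>0$ implies $(\chi+\mu)(a)\geq0$, so
\begin{equation}\label{prop}
\chi+\mu=c\chi\qquad\text{for some }c\geq0 .
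\end{equation}
It follows that all the weights of $TV$ lie on the line $\R\mu$. The space $TV$ is stable under $\fs^+$, and by \eqref{rank} no simple root lies on $\R\mu$. So the simple root spaces kill $TV$, and hence so does $\fs^+$. Since $V'$ has no fixed vectors, the weights of $TV$ are therefore dominant and nonzero.

On the other hand $T(\fs^+V)=\fs^+TV=0$. So $TV_\chi\neq0$ for some weight $\chi$ of $V/\fs^+V$. Such a weight is antidominant and nonzero. By \eqref{prop}, $\chi+\mu$ is antidominant, which is a contradiction.
\end{proof}

\begin{prop}\label{affine}
Let $F:U\to U'$ be a Borel map. Suppose that for every compact $B\subseteq U$ there is a compact $B'\subseteq U'$ such that
\begin{equation}\label{star}
u^{-1}v\in q\cdot B\quad\Longrightarrow\quad F(u)^{-1}F(v)\in q\cdot B'
\end{equation}
for all $u,v\in U$ and $q\in Q$. Then $F(u)=F(1)\,T(u)$ for a continuous $S$-equivariant homomorphism $T:U\to U'$.
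\end{prop}
\begin{proof}
We may assume $F(1)=1$. Note that $F$ is locally bounded. Let $\fu,\fu'$ be the Lie algebras of $U,U'$. We first show that for good $g$ and all $a\in\fa$,
\begin{equation}\label{foliation}
u^{-1}v\in\exp(g\fu_a^{>})\quad\Longrightarrow\quad F(u)^{-1}F(v)\in\exp\big(g(\fu')_a^{\geq}\big).
\end{equation}
Put $q_t=[g\exp ta]$. Then $q_t=g\exp(ta)b_t$, where $b_t^{\pm1}$ acts on $\fu$ and $\fu'$ with norm $e^{o(t)}$. Hence $q_t^{-1}\cdot(u^{-1}v)\to1$ as $t\to\infty$. By \eqref{star}, $q_t^{-1}\cdot(F(u)^{-1}F(v))$ stays bounded. So $g^{-1}\log(F(u)^{-1}F(v))$ has no component of weight $\chi$ with $\chi(a)<0$. This is \eqref{foliation}.

We now induct on the nilpotency class of $U'$. Let $Z$ be the last nontrivial term of its lower central series, with Lie algebra $\fz$. By induction, $F$ is an equivariant homomorphism modulo $Z$. Lift the derivative of that homomorphism to an equivariant linear map $T_0:\fu\to\fu'$, and put $F_0=\exp\circ\, T_0\circ\log$. Then $F=F_0\exp\zeta$ for a locally bounded Borel function $\zeta:U\to\fz$.

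Identify $\fu$ with the left-invariant vector fields on $U$. Then $F_0^{-1}dF_0=T_0+\Theta_0$, where $\Theta_0$ is a smooth function with values in $\Hom(\fu,\fz)$. Put $\Theta=\Theta_0+d\zeta$, a distribution with values in the same space. The Maurer--Cartan equation for $F_0$, together with $d^2\zeta=0$, gives
\begin{equation}\label{MC}
X\Theta(Y)-Y\Theta(X)=\Theta([X,Y])+T_0[X,Y]-[T_0X,T_0Y].
\end{equation}

For $X\in\fu$ we have
\begin{multline*}
F(u)^{-1}F(u\exp tX)\\
=\exp(tT_0X)\exp\Big(\int_0^t\Theta_0(X)(u\exp rX)\,dr+\zeta(u\exp tX)-\zeta(u)\Big).
\end{multline*}
Let $g$ be good and $X\in g\fu_a^{>}$. Then $T_0X\in g(\fu')_a^{\geq}$, so by \eqref{foliation} the expression in large parentheses lies in $g\fz_a^{\geq}$. Differentiating at $t=0$ in the sense of distributions shows that $\Theta(X)$ takes values in $g\fz_a^{\geq}$. After pairing with a test function this is a closed condition on $g$, so it holds for all $g$. By Lemma \ref{linear}, $\Theta$ takes values in $\Hom_S(\fu,\fz)$.

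Pair \eqref{MC} with a test function, and let $b(X,Y)$ be the value of $X\Theta(Y)$. Then $b\in\fu^*\otimes\Hom_S(\fu,\fz)$. This representation is a sum of copies of $\fu^*$, so it has no fixed vectors, and neither does its image under antisymmetrization. But the right side of \eqref{MC} is an $S$-invariant bilinear map. Hence both sides of \eqref{MC} vanish.

So $b$ is symmetric, and it is equivariant in each variable separately. For $s,s'\in S$ this gives
$$ss'\,b(X,Y)=b(sX,s'Y)=s's\,b(X,Y).$$
Since $S$ is perfect and $\fz$ has no fixed vectors, $b=0$. Thus $\Theta$ is constant. The vanishing of the right side of \eqref{MC} says that $T_0+\Theta$ is a homomorphism of Lie algebras, and it is equivariant.

Let $T:U\to U'$ be the corresponding homomorphism of groups. Then $F=T\exp\zeta_1$ with $d\zeta_1=0$, so $F=zT$ almost everywhere for some $z\in Z$. Finally let $u$ be arbitrary, and fix a compact neighborhood $B$ of $1$. For each $q$ there is $v\in u(q\cdot B)$ with $F(v)=zT(v)$. By \eqref{star}, the elements $q^{-1}\cdot(F(u)^{-1}zT(u))$ form a bounded set. By Proposition \ref{sections}(1), $F(u)=zT(u)$. Taking $u=1$ gives $z=1$.
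\end{proof}

\begin{prop}\label{overid}
Let $f:U\rtimes Q\to U'\rtimes Q$ be an $L$-quasi-isometry that sends each coset $Uq$ into the $L$-neighborhood of $U'q$. Then there are a unique $u_0\in U'$ and a unique equivariant isomorphism $T:U\to U'$ such that $f$ is at bounded distance from
$$uq\mapsto u_0T(u)q .$$
The distance is bounded in terms of $L$, and $T$ lies in a compact set of isomorphisms that depends only on $L$.
\end{prop}
\begin{proof}
After a bounded change, $f$ is Borel and $f(uq)=f_q(u)q$ with $f_q(u)\in U'$. Two points $uq$ and $vq'$ are close exactly when $q^{-1}q'$ and $q^{-1}\cdot(u^{-1}v)$ are both bounded. So for every $u$ the map $q\mapsto f_q(u)$ is a $B$-Lipschitz section, with $B$ depending only on $L$. Proposition \ref{sections} gives a unique $F(u)\in U'$ with $F(u)^{-1}f_q(u)\in q\cdot B'$ for all $q$. This condition describes the graph of $F$, so $F$ is Borel.

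Now $f$ is uniformly close to $uq\mapsto F(u)q$. Hence $F$ satisfies \eqref{star}, with constants depending only on $L$, and Proposition \ref{affine} gives $F=u_0T$. Uniqueness follows from Proposition \ref{sections}(1). Applying all this to a coarse inverse of $f$, and using uniqueness, we see that $T$ is an isomorphism. By \eqref{star} with $q=1$, both $T$ and $T^{-1}$ send a fixed neighborhood of $1$ into a fixed compact set.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem \ref{strong}(1)]
Regard the quasi-isometry as a map $f:\hat\Gamma\to\hat\Gamma'$. By Proposition \ref{anchored} and the remark in Section \ref{proofmain}, it descends to a quasi-isometry $Q\to Q'$. By Theorem \ref{semisimple}, the latter is at bounded distance from an isomorphism of the adjoint groups. This lifts to an isomorphism $\theta:S\to S'$ with $\theta(Q)$ commensurable with $Q'$.

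Identify $S'$ with $S$ by $\theta$, and pass to subgroups of finite index so that $Q=Q'$. By Proposition \ref{overid}, $f$ is at bounded distance from $uq\mapsto u_0T(u)q$. Hence it is at bounded distance from the restriction of the isomorphism
$$\Phi(us)=u_0T(u)s\,u_0^{-1}.$$

For uniqueness, let $\Phi\in\Aut(G)$ induce the trivial element of $QI(\Gamma)$. It induces the identity on $S$ by Theorem \ref{semisimple}(1). Since Levi subgroups are conjugate under $U$, it has the form just displayed. By the uniqueness in Proposition \ref{overid}, $u_0=1$ and $T$ is the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strong}(2)]
Let $\Lambda$ be quasi-isometric to $\hat\Gamma$. Transporting left multiplication gives self quasi-isometries $f_\lambda$ of $\hat\Gamma$ with uniform constants, and $\lambda\mapsto f_\lambda(1)$ is a quasi-isometry. By part (1) we obtain a homomorphism $\Lambda\to\Aut(G)$.

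By Theorem \ref{fiber} and its proof, the $f_\lambda$ descend uniformly to $Q$, and the image of $\Lambda$ in $QI(Q)$ is commensurable with $Q$ by Theorem \ref{semisimple}(2). Choose a torsion-free subgroup $Q_1<Q$ of finite index that lies in this image, and let $\Lambda_1<\Lambda$ be its preimage.

Suppose that $\lambda\in\Lambda_1$ maps to $q_\lambda\in Q_1$. Then $q_\lambda^{-1}f_\lambda$ descends to a quasi-isometry of $Q$ at bounded distance from the identity. By Lemma \ref{tame} this distance is uniformly bounded. By Proposition \ref{overid}, $f_\lambda$ is uniformly close to a map
$$uq\mapsto g_\lambda T_\lambda(u)q,\qquad g_\lambda\in U\rtimes Q_1,$$
where the $T_\lambda$ lie in a compact set of equivariant automorphisms of $U$. By uniqueness, $\lambda\mapsto(g_\lambda,T_\lambda)$ is a homomorphism to $U\rtimes(Q_1\times H)$, for a compact group $H$ of such automorphisms. It has the same kernel as $\Lambda\to\Aut(G)$. Since $\lambda\mapsto g_\lambda$ is a quasi-isometry, that kernel is finite, and the image $\bar\Lambda$ is discrete and cocompact.

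The group $\bar\Lambda\cap(U\rtimes H)$ is a cocompact lattice in $U\rtimes H$. By Auslander's theorem \cite{Aus}, it contains $\bar\Lambda\cap U$ with finite index. So the image of $\bar\Lambda$ in $Q_1\times H$ maps onto $Q_1$ with finite kernel. This image is finitely generated and linear, hence residually finite. It is therefore virtually the graph of a homomorphism from a finite index subgroup of $Q_1$ to $H$. A homomorphism from an irreducible non-uniform lattice of higher rank to a compact Lie group has finite image \cite{Margulis}. So a finite index subgroup of $\bar\Lambda$ is a cocompact lattice in $U\rtimes Q_1$, and hence a lattice in $G$.

Finally let $U$ be abelian. Consider a cocompact lattice $\Delta<U\rtimes Q_2$ that maps onto a finite index subgroup $Q_2<Q$, and put $A=\Delta\cap U$. Its extension class in $H^2(Q_2;A)$ vanishes in $H^2(Q_2;U)=H^2(Q_2;A)\otimes\R$, so it is torsion. Hence $\Delta$ embeds with finite index in $\frac1mA\rtimes Q_2$ for some $m$. For two such lattices over the same $Q_2$, the rational representations $A\otimes\Q$ become isomorphic over $\R$. So they are isomorphic over $\Q$, and the two lattices are commensurable. Apply this to finite index subgroups of $\bar\Lambda$ and $\Gamma$.
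\end{proof}

\appendix
\section{Lipschitz sections}

We prove Proposition \ref{sections}. The plan is to take limits of a section along Weyl chambers, and to use the walls to show that the resulting boundary function is a matrix coefficient. Comparing limits along different directions of a flat is a standard device in higher rank rigidity; see \cite{KS}.

\subsection*{Reduction to an irreducible representation}
Part (1) is a statement about $\log u\in\fu$. For part (2) we induct on the nilpotency class. Let $Z$ be the last nontrivial term of the lower central series. Lifting the solution for $U/Z$, we find $v\in U$ with
$$v^{-1}\sigma(q)=z(q)\,(q\cdot b(q)),$$
where $z(q)\in Z$ and $b(q)$ lies in a fixed compact set. Then $z$ is a Lipschitz section of $Z$ with controlled constants, and it suffices to treat $z$.

After complexifying and decomposing, we may thus assume in both parts that $U=V$ is a nontrivial irreducible complex representation of $S$. In part (2) we may assume that
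$$|q^{-1}(\sigma(qs)-\sigma(q))|\leq1$$
for all $q$ and all generators $s$. All constants below are independent of $\sigma$.

Let $\lambda$ be the lowest restricted weight of $V$. It is antidominant and nonzero. Let $\pr:V\to V/\fs^+V\cong V_\lambda$ be the projection. If $E\subseteq S$ is compact and has positive measure, then by analyticity and irreducibility
\begin{equation}\label{norm}
w\mapsto\int_E|\pr(g^{-1}w)|\,dg\quad\text{is a norm on }V.
\end{equation}

Fix $a_0$ in the open positive chamber, so that $\lambda(a_0)<0$. If $\{q^{-1}w\}$ is bounded and $g$ is good, then $|\exp(-ta_0)g^{-1}w|\leq e^{o(t)}$. This forces $\pr(g^{-1}w)=0$. By \eqref{norm}, $w=0$, which proves part (1).

\subsection*{Boundary values}
Extend $\sigma$ to $S$ by $\sigma(g)=\sigma([g])$. The word metric of $Q$ is quasi-isometric to the restriction of $d$, by Lubotzky, Mozes and Raghunathan \cite{LMR}. So $[g]$ and $[g']$ are joined in $Q$ by a path of length $O(1+\delta(g)+d(g,g'))$. Summing the increments of $\sigma$ along this path gives
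\begin{equation}\label{increment}
|g^{-1}(\sigma(g')-\sigma(g))|\leq Ce^{C(\delta(g)+d(g,g'))}.
\end{equation}

Let $a$ lie in the closed positive chamber, with $\lambda(a)<0$. Let $S_a$ be the parabolic subgroup of those $p$ for which $\exp(-ta)\,p\exp(ta)$ stays bounded as $t\to+\infty$. Let $V(a)$ be the quotient of $V$ by the sum of the $V_\chi$ with $\chi(a)>\lambda(a)$. It is a representation of $S_a$, and $\pr$ factors through it. Put
$$\beta_a(g)=\lim_{t\to\infty}\ g^{-1}\sigma(g\exp ta)\quad\text{in }V(a).$$

If $g$ is good, then by \eqref{increment} the increment between times $t$ and $t+1$ is at most $e^{t\lambda(a)+o(t)}$. So the limit exists. For $p\in S_a$ the rays $gp\exp ta$ and $g\exp ta$ stay at bounded distance. The same estimate then shows that $\beta_a(gp)$ exists and that
\begin{equation}\label{equivariance}
\beta_a(gp)=p^{-1}\beta_a(g).
\end{equation}

Write $\beta=\beta_{a_0}$. It takes values in $V_\lambda$ and is equivariant under the minimal parabolic subgroup $S_{a_0}$. Along the segment from $ta$ to $ta_0$ we have $\lambda\leq-ct$ for some $c>0$. Summing \eqref{increment} along this segment shows that $\pr\beta_a(g)=\beta(g)$ for good $g$.

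For each simple root $\alpha$, choose $a$ on which $\alpha$ vanishes and all other simple roots are positive. By \eqref{rank}, $\lambda(a)<0$. Write $S_\alpha=S_a$. By \eqref{equivariance}, for almost every $g$,
\begin{equation}\label{wall}
\beta(gp)=\pr\big(p^{-1}\beta_a(g)\big)\qquad\text{for almost every }p\in S_\alpha .
\end{equation}
In the same way, the coordinates of the right translates of $\beta$ by $S_\alpha$ are linear combinations of the coordinates of $\beta_a$. So they span a finite-dimensional space of functions modulo null sets.

\subsection*{The function $\beta$ is locally bounded}
Let $K$ be a maximal compact subgroup of $S$, with $\fa$ in the corresponding Cartan complement. Let $K_\alpha$ be the identity component of $K\cap S_\alpha$, with Haar probability measure $m_\alpha$. Both sides of \eqref{wall} are equivariant under $S_{a_0}$. So for almost every $k\in K$, the function $k'\mapsto\beta(kk')$ on $K_\alpha$ agrees almost everywhere, and at $k'=1$, with a member of a fixed finite-dimensional space of continuous functions.

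By compactness there is $\eta>0$ such that each member of that space is at least half of its supremum on a set of measure at least $\eta$. Put $E_t=\{k\in K:|\beta(k)|>t\}$. Then $m_\alpha(k^{-1}E_t)\geq\eta$ for almost every $k\in E_{2t}$. Iterating, we get
$$(m_{\alpha_1}*\cdots*m_{\alpha_j})(k^{-1}E_t)\geq\eta^j\qquad\text{for almost every }k\in E_{2^jt}.$$

The Lie algebras of the $K_\alpha$ generate that of $K$. So we can choose the sequence $\alpha_1,\dots,\alpha_j$ to make this convolution absolutely continuous. The Haar measure of $E_t$ tends to zero. For large $t$ the left side is therefore less than $\eta^j$ for every $k$, and $E_{2^jt}$ is null. Thus $\beta$ is essentially bounded on $K$, and by equivariance it is essentially bounded on compact subsets of $S$.

\subsection*{The function $\beta$ is a matrix coefficient}
Convolve $\beta$ on the left with a smooth function of compact support. The result $\beta'$ is smooth and $S_{a_0}$-equivariant, and its right translates by each $S_\alpha$ still span a finite-dimensional space.

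The dual of $V/\fs^+V$ is the highest restricted weight space of $V^*$, and it is irreducible under $S_{a_0}$. By equivariance, $\ell\mapsto\ell\circ\beta'$ is a map of $S_{a_0}$-modules from this space to $C^\infty(S)$, where $S$ acts by right translation. Choose a Borel subalgebra of $\fs\otimes\mathbb C$ inside the complexified Lie algebra of $S_{a_0}$, and let $\ell_0\in V^*$ be a highest weight vector for it. Then $\ell_0\circ\beta'$ is either zero or a highest weight vector of the same weight.

Each negative simple root vector of $\fs\otimes\mathbb C$ lies in the complexified Lie algebra of some $S_\alpha$, so it acts nilpotently on $\ell_0\circ\beta'$. By the standard presentation of finite-dimensional highest weight modules, $\ell\mapsto\ell\circ\beta'$ extends to a map of $\fs$-modules $V^*\to C^\infty(S)$. Since $S$ is connected, this map is $S$-equivariant. Evaluation at $1\in S$ defines a vector $v'\in V$, and $\beta'(g)=\pr(g^{-1}v')$ for all $g$.

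Functions of this form make up a finite-dimensional space, which is closed in $L^1_{\mathrm{loc}}(S)$. Letting the smoothing function tend to a point mass, we find $v\in V$ with
$$\beta(g)=\pr(g^{-1}v)\qquad\text{for almost every }g .$$

\subsection*{Conclusion}
Summing \eqref{increment} along the ray $g\exp ta_0$ gives, for good $g$,
$$|\beta(g)-\pr(g^{-1}\sigma(g))|\leq\Psi(g):=C\sum_{t=0}^\infty e^{t\lambda(a_0)+C\delta(g\exp ta_0)}<\infty .$$
The function $\Psi$ is invariant under left multiplication by $Q$, and it does not depend on $\sigma$. Fix a compact set $E\subseteq S$ of positive measure on which $\Psi$ is bounded.

Let $q\in Q$ and $g\in E$. Apply the last inequality at $qg$, and use \eqref{increment} to replace $\sigma(qg)$ by $\sigma(q)$. We obtain
$$\big|\pr\big(g^{-1}q^{-1}(\sigma(q)-v)\big)\big|\leq C'\qquad\text{for almost every }g\in E .$$
By \eqref{norm}, $|q^{-1}(\sigma(q)-v)|$ is bounded independently of $q$ and of $\sigma$. This proves part (2). \qed

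\end{document}
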